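\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
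\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\title[Zero entropy automorphisms and rational curves]{Polynomial growth of zero entropy automorphisms and rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fastest possible growth of $(g^m)^*$ on $H^{1,1}(X,\C)$, for a zero entropy automorphism $g$ of a compact K\"ahler manifold $X$, in terms of the dimensions of $X$ and of its maximal rationally connected quotient. For rationally connected manifolds the growth is $O(m^8)$, whatever the dimension.

The proof shows that, on a projective manifold, growth faster than $m^4$ always comes from an abelian scheme. We also describe the equality case of the bound $O(m^{2(n-1)})$ of Dinh, Lin, Oguiso and Zhang for projective manifolds of dimension $n\ge3$.
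\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a zero entropy automorphism of a compact K\"ahler manifold $X$ of dimension $n\ge1$. An iterate of $g$ acts unipotently on cohomology, and there is an integer $r(X)=r(X,g)\ge0$ such that
$$\|(g^m)^*:H^{1,1}(X,\C)\circlearrowleft\|\simeq m^{2r(X)}\qquad(m\to\infty).$$
Extending work of Lo Bianco on threefolds \cite{Lo}, Dinh, Lin, Oguiso and Zhang \cite[Theorem 1.1]{DLOZ} proved that
\begin{equation}\label{e:DLOZ}
r(X)\le n-1 .
\end{equation}
They also bounded the growth on every $H^{p,q}$, where the sharp exponent $p(n-p)+q(n-q)$ was recently obtained by Hu and Jiang \cite[Corollary 1.5]{HJ}. These bounds are attained on powers of an elliptic curve, so nothing more can be said in terms of $n$ alone.

In this paper we identify the geometric source of fast growth and use it to sharpen \eqref{e:DLOZ}. We state the numerical consequences first.

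\subsection{Polynomial growth and rationally connected fibrations}

\begin{theorem}\label{t:main}
Let $g$ be a zero entropy automorphism of an $n$-dimensional compact K\"ahler manifold $X$, with $n\ge1$. Let $z$ be the dimension of the maximal rationally connected quotient of $X$, and put
$$n^\flat:=\max\{z,\ \min\{n-z,5\}\}.$$
Then
$$\|(g^m)^*:H^{1,1}(X,\C)\circlearrowleft\|=O\big(m^{2(n^\flat-1)}\big),$$
and the exponent is attained for every pair $(n,z)$ with $0\le z\le n$. In particular the growth is $O(m^8)$ if $X$ is rationally connected.

On $H^{p,q}(X,\C)$ the growth is $O(m^{(p'+q')(n^\flat-1)})$, where $p'=\min\{p,n-p\}$ and $q'=\min\{q,n-q\}$.
\end{theorem}

This is \cite[Theorem 1.1]{DLOZ} with $n$ replaced by $n^\flat$. We have $n^\flat<n$ for all uniruled manifolds, except the rationally connected ones of dimension at most $5$. The theorem follows from a relative statement.

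\begin{theorem}\label{t:rel}
Let $X\to Z$ be a $g$-equivariant surjective holomorphic map of compact K\"ahler manifolds, where $g$ has zero entropy. If the general fiber is rationally connected of dimension $d\ge1$, then
$$r(X)\le\max\{r(Z),\ \min\{d,5\}-1\}.$$
\end{theorem}

\subsection{Automorphisms of fast growth}

On a surface, an automorphism with $r(X)=1$ preserves a genus one fibration; for rational surfaces this is Gizatullin's theorem \cite{Gi}. Behind Theorem \ref{t:rel} is the following structure theorem in arbitrary dimension.

\begin{theorem}\label{t:str}
Assume that $X$ is projective and that $r:=r(X)\ge3$. Then there exist a non-uniruled projective manifold $T$, a zero entropy automorphism $\tau$ of $T$ with $r(T,\tau)=r$, a finite group $\Gamma\subset\Aut(T)$ commuting with $\tau$, and a dominant rational map $X\dto T/\Gamma$ which semi-conjugates an iterate of $g$ to the map induced by $\tau$. They are of one of the following two types.
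\begin{itemize}
\item[(a)] $T$ is the $r$-th fiber power of an abelian scheme $\cA\to B$ over a projective manifold, and for some section $\sigma$,
$$\tau(b;x_1,\dots,x_r)=(b;\,x_1+\sigma(b),\,x_2+x_1,\dots,x_r+x_{r-1}).$$
The group $\Gamma$ acts on $(\cA\to B,\sigma)$. It acts faithfully on $B$, and the stabilizer of each $b\in B$ acts faithfully on $\cA_b$.
\item[(b)] $T=A^{r+1}$ for an abelian variety $A$, $\Gamma$ is trivial, and for some $c\in A$,
$$\tau(x_0,\dots,x_r)=(x_0+c,\,x_1+x_0,\dots,x_r+x_{r-1}).$$
\end{itemize}
\end{theorem}

The same proof shows that the example of \cite[\S4.1]{DLOZ} is essentially the only way to reach equality in \eqref{e:DLOZ}.

\begin{theorem}\label{t:rigid}
Assume that $X$ is projective of dimension $n\ge3$. Then $r(X)=n-1$ if and only if there are an elliptic curve $E$, a point $c\in E$, a subgroup $\Gamma\subset\Aut(E,0)$ fixing $c$, and a generically finite dominant rational map $X\dto E^n/\Gamma$ which semi-conjugates an iterate of $g$ to the map induced by
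$$(x_1,\dots,x_n)\mapsto(x_1+c,\,x_2+x_1,\dots,x_n+x_{n-1}).$$
If moreover $n\ge6$, then $\kappa(X)\ge0$.
\end{theorem}

Thus every other projective pair $(X,g)$ with $n\ge3$ has growth $O(m^{2(n-2)})$. We prove Theorems \ref{t:str} and \ref{t:rigid} only for projective manifolds, and in Theorem \ref{t:main} we claim optimality only on $H^{1,1}$.

\subsection{Nilpotency classes}

For a zero entropy subgroup $G\subset\Aut(X)$, let $c_{\rm ess}(G,X)$ be the nilpotency class of the image in ${\rm GL}(H^{1,1}(X,\R))$ of a finite-index subgroup acting unipotently \cite[\S1.4]{DLOZ}.

\begin{corollary}\label{c:nil}
The number $c_{\rm ess}(G,X)$ is bounded in terms of $z$ only.
\end{corollary}

In particular, for large $n$ no rationally connected manifold has $c_{\rm ess}(G,X)=n-1$. For such $n$ this answers the rationally connected case of \cite[Question 4.3]{DLOZ} in the negative.

\subsection{Primitive fibrations}

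We write $X$ as a tower of equivariant fibrations which cannot be factored further, and ask at which step the growth is created. The main point, Theorem \ref{t:prim}, concerns the steps whose fibers have no holomorphic $1$-form. Note that $g$ moves the fibers, so that it acts on the generic fiber only semilinearly.

The proof of Theorem \ref{t:prim} compares jets on a $\PP^1$-bundle over the square of the fiber with a rank bound along the diagonal, by means of Frobenius. This idea is taken from OpenAI's work on nonvanishing and abundance \cite{OAI}; see also the survey \cite{CP}. We use no result of \cite{OAI} and prove the variant that we need. The principle that small Seshadri constants produce fibrations goes back to \cite{EKL,HK,Na}. The constant $5$ comes from the Reid--Tai criterion, which was applied to quotients of abelian varieties by Koll\'ar and Larsen \cite{KL}.

\subsection*{Terminology and Notation}

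A \emph{system} is a compact K\"ahler manifold with a zero entropy automorphism, always denoted by $g$. Maps between systems are equivariant. We replace $g$ by an iterate whenever convenient. In particular $g^*$ is unipotent on cohomology, and we put $N:=\log g^*$. \emph{Periodic} means stable under an iterate of $g$. A \emph{fibration} is a surjective morphism with connected fibers, and a \emph{cover} is a generically finite surjective morphism. We write $q(V)=h^1(V,\cO_V)$, and $\NS$ for the real N\'eron--Severi space.

For classes, $\alpha\le\beta$ means that $\beta-\alpha$ is pseudo-effective. The symbols $\lesssim$ and $\simeq$ denote inequalities and two-sided inequalities up to positive constants. Pullbacks to birational models are often omitted from the notation. We use freely Fujita approximation, the Khovanskii--Teissier inequalities and Siu's bigness criterion \cite{La}. We also use the theorem of \cite{BDPP} that a divisor class is pseudo-effective if and only if it is non-negative on all covering families of curves.

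\section{Equivariant fibrations and heights}

\subsection{Models and growth exponents}\label{ss:models}

A big class $\alpha$ lies between two positive multiples of a K\"ahler class $\omega$. Hence
\begin{equation}\label{e:big}
\|(g^m)^*\alpha\|\simeq m^{2r(X)}.
\end{equation}
It follows that $r$ is unchanged under covers. It does not increase on passing to an image, or to an equivariant resolution of an invariant subvariety. For a product it is the maximum over the factors. The class $N^{2r(X)}\omega$ is nef and non-zero, being a limit of multiples of $(g^m)^*\omega$.

Every meromorphic fibration preserved by $g$ has a model which is a fibration of systems. Indeed, $g$ acts holomorphically on the closure of the family of general fibers in the cycle space, which is a K\"ahler space \cite{BV}, and one applies functorial resolution. Similarly, if $X$ is projective and $g$ extends to a finite extension of $\C(X)$, normalization and resolution give a cover by a system.

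Let $\pi:X\to Y$ be a fibration of projective systems. We denote by $V$ its generic fiber, a smooth projective geometrically integral variety over $\kk:=\C(Y)$. The map $g$ acts semilinearly on $V$, and unipotently on the quotient $\NS(V)$ of $\NS(X)$. This defines $r(V)$, and \eqref{e:big} holds on $V$. The exponent is again even, since an ample class stays ample under both $g^m$ and $g^{-m}$.

We call $\pi$ \emph{primitive} if $\dim V\ge1$ and no field $\kk\subsetneq Q\subsetneq\kk(V)$ which is algebraically closed in $\kk(V)$ is periodic. After a change of models, every fibration is a composition of primitive ones.

\begin{lemma}\label{l:basic}
Let $\pi:X\to Y$ be a fibration of systems of relative dimension $d\ge1$. In {\rm(2)} and {\rm(3)}, assume that $X$ and $Y$ are projective.
\begin{enumerate}
\item If $K_X$ or $-K_X$ is big on the general fibers, then $r(X)=r(Y)$.
\item $r(V)\le d-1$.
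\item If $q(V)=0$, and $r(V)=0$ or $d=2$, then $r(X)=\max\{r(Y),r(V)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{e:big} to $\pm c_1(K_X)+\pi^*\omega_Y$, which is big for a large K\"ahler class $\omega_Y$.

(2) Let $y=\dim Y$. Pull back a quasi-nef sequence of $Y$, and complete it to one of $X$ by the induction in \cite[Lemma 3.3]{DLOZ}. In the associated increasing filtration $(F_i)$, the classes in $F_y$ have degree zero on the fibers of $\pi$. For $H$ ample and $1\le j\le r(X)$, \cite[Theorem 1.3(2)]{DLOZ} gives $(g^*-1)^{2j}H\in F_{\dim X-j}$. If $j=r(V)\ge1$, this class is nef and non-zero on $V$. Hence $\dim X-j>y$.

(3) Let $\Sigma\subset Y$ be the set of critical values. Let $\cE_Y$ and $\cE_X$ be spanned by the classes of the prime divisors contained in $\Sigma$ and in $\pi^{-1}(\Sigma)$. These divisors are periodic, so $N$ kills both spaces. Since $q(V)=0$, the sequence
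\begin{equation}\label{e:exact}
\NS(Y)/\cE_Y\to\NS(X)/\cE_X\to\NS(V)\to0
\end{equation}
is exact. The map $\alpha\mapsto\pi_*(\alpha^{d+1})$ from the middle term to the first is well defined and equivariant, and
\begin{equation}\label{e:push}
\pi_*\big((\alpha+\pi^*\beta)^{d+1}\big)=\pi_*(\alpha^{d+1})+(d+1)(\alpha|_V)^d\,\beta .
\end{equation}

Let $H$ be ample on $X$. If $r(V)=0$, then $H|_V$ has a unique lift $\alpha$ to the middle term with $\pi_*(\alpha^{d+1})=0$, and this lift is invariant. Suppose that $d=2$. The intersection form on $\NS(V)$ is non-degenerate, so each cubic form is uniquely the sum of a harmonic one and a multiple of this quadratic form. By \eqref{e:push} there is a unique linear section $\iota$ of \eqref{e:exact} for which $x\mapsto\pi_*(\iota(x)^3)$ is harmonic. By uniqueness it is equivariant.

In both cases $H=\alpha+\pi^*\beta$ in $\NS(X)$, with $N^{2r(V)+1}\alpha\in\cE_X$. Thus $2r(X)\le\max\{2r(V)+1,2r(Y)\}$.
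\end{proof}

For $g=\rm id$, the next lemma is a form of a result of Campana and Fujiki on algebraic reductions; see \cite{Fu}.

\begin{lemma}\label{l:ros}
Let $X\to Y$ be a fibration of systems, and $L$ a line bundle with $g^*L\cong L$. Suppose that $|L|_{X_y}|$ maps a general fiber $X_y$ bimeromorphically onto $V_y\subset\PP^l$. If all $g$-invariant meromorphic functions on $X$ are constant on the general fibers, then the stabilizer of $V_y$ in ${\rm PGL}_{l+1}$ has a dense orbit in $V_y$.
\end{lemma}

\begin{proof}
A general point $x\in X_y$ and a basis of $H^0(X_y,L)$ give a point $(V_y,x)$ of ${\rm Chow}(\PP^l)\times\PP^l$. The Zariski closure $S$ of all these points is irreducible and ${\rm PGL}_{l+1}$-stable. An invariant rational function on $S$ defines a $g$-invariant function on $X$. It is meromorphic, as one sees using local meromorphic frames of the direct image of $L$. By Rosenlicht's theorem such functions separate the general orbits in $S$. So $(V_y,x)$ and $(V_y,x')$ lie in one orbit for general $x,x'\in X_y$.
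\end{proof}

\subsection{Abelian varieties over function fields}\label{ss:ab}

Let $X$ be a projective system. A \emph{$g$-abelian variety} over $\C(X)$ is a polarized abelian variety $A$ with a semilinear automorphism over $g$ which respects the group law and the polarization. It gives an action $g^*$ on $A(\C(X))$. The action on $\End(A)$ preserves the positive definite Rosati form, so after iteration it is trivial.

Let $X'\to X$ be the cover obtained by adjoining the $3$-torsion points of $A$. We call it the \emph{level cover}. After iteration, a lift of $g$ to $X'$ fixes these points. Let $\cU\to\cM$ be the universal family over the fine moduli space of polarized abelian varieties of the given dimension and degree, with a basis of the $3$-torsion. The classifying map $X'\dto\cM$ is then $g$-invariant. A point $s\in A(\C(X'))$ is a rational map $X'\dto\cU$ over $\cM$, and $g^*s=s\circ g$.

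Let $\hat h$ be the N\'eron--Tate height with respect to an ample class $H$ on $X$. Let $\Lambda$ be the quotient of $A(\C(X))$ by the points having a multiple in the $\C(X)/\C$-trace. By the Lang--N\'eron theorem \cite{Co}, $\Lambda$ is a lattice and $\hat h$ is positive definite on $\Lambda_\R$. This lattice injects into the corresponding lattice over any larger function field.

\begin{lemma}\label{l:height}
After iteration, $g^*$ is unipotent on $\Lambda$. Let $\delta(s)$ be the degree of the polynomial map $m\mapsto(g^m)^*s\in\Lambda_\R$. Then $\delta(s)\le r(X)$.

Suppose that $\pi:X\to Y$ is a fibration, that $A$ comes from a $g$-abelian variety over $\C(Y)$, and that $s:V\to A$ is generically finite. Then $r(X)=\max\{r(Y),\delta(s)\}$.
\end{lemma}

\begin{proof}
We may pass to the level cover. Embed $\cU$ in a projective space, and let $D_s$ be the pullback of a general hyperplane by $s:X\dto\cU$. Then $D_{g^*s}\sim g^*D_s$. The number $D_s\cdot H^{\dim X-1}$ is a Weil height of $s$ for an ample line bundle on $A$. Hence
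\begin{equation}\label{e:height}
1+\hat h((g^m)^*s)\simeq1+\|(g^m)^*D_s\|\lesssim m^{2r(X)}.
\end{equation}
With Kronecker's theorem this gives the first assertions. For the last one, apply \eqref{e:big} to the big class $D_s+\pi^*H_Y$, with $H_Y$ ample.
\end{proof}

\begin{lemma}\label{l:alb}
Let $X\to Y$ be a primitive fibration with $q(V)>0$. Then either $K_V$ is big, or there is a generically finite morphism from $V$ to a $g$-abelian variety over $\C(Y)$.
\end{lemma}

\begin{proof}
By primitivity, the map to the Albanese torsor $V_0$ is generically finite onto its image. So $\kappa(V)\ge0$, and the Iitaka fibration shows that $\kappa(V)\in\{0,\dim V\}$. If $\kappa(V)=0$, then $V\to V_0$ is birational \cite{Ka}. Let $A$ be the Albanese variety and $H$ an ample class on $V_0$. If $r(V)>0$, the invariant class $N^{2r(V)}H$ is nef, non-zero and not big. Its kernel in $A$ then defines an invariant fibration, against primitivity. So $H$ is invariant and makes $A$ a $g$-abelian variety. Finally, the torsor $V_0$ has finite order, so it has a finite morphism to $A$.
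\end{proof}

\section{Primitive fibrations without irregularity}

\begin{theorem}\label{t:prim}
Let $V$ be the generic fiber of a primitive fibration of projective systems, and $H$ an ample divisor on $V$. Assume that $q(V)=0$ and $r(V)\ge1$. Then $r(V)=1$, and $N^2H$ is a rational linear combination of classes of periodic prime divisors of $V$.
\end{theorem}

We keep these hypotheses throughout the section, and put
$$d=\dim V,\qquad r=r(V),\qquad F=N^{2r}H,\qquad H_j=(g^j)^*H.$$
On $V$, numerical and $\Q$-linear equivalence agree. Points, curves and birational models are taken over $\bar\kk$, which is abstractly isomorphic to $\C$. A point is very general if it is generic over a countable algebraically closed field of definition of the data. Spaces of sections of divisors are viewed inside the function field.

\subsection{Successive minima}

Let $D$ be a big $\Q$-divisor on a smooth projective geometrically integral $\kk$-variety $U$ of dimension $l$, and let $x$ be very general. Let $B_t(D,x)$ be the common zero locus of all sections $s$ of the multiples $mD$ with $\ord_xs>mt$. Following Ambro and Ito \cite{AI}, put
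$$\eps_i(D):=\inf\{t\ge0:\ {\rm codim}_xB_t(D,x)<i\}.$$
Then $\eps_1\ge\dots\ge\eps_l$, and $\eps_1$ is the supremum of the ratios $\ord_x(s)/m$. It is proved in \cite{AI} that
\begin{equation}\label{e:AI}
\eps_1\cdots\eps_l\le\vol(D)\le l!\,\eps_1\cdots\eps_l,
\end{equation}
and that $\eps_l$ is the Seshadri constant at $x$ when $D$ is semiample. Applying the latter to the moving parts of the systems $|mD|$, we see that if $\eps_l(D)$ exceeds an integer $a$, then some $mD$ generates $ma$-jets at $x$.

\begin{lemma}\label{l:gap}
Let $C\ge1$ and assume that $\eps_1(D)>(2C\,l!)^l\eps_l(D)$. Then $U$ has a rational fibration over $\kk$, with base and fibers of positive dimension, having the following properties.
\begin{enumerate}
\item It is preserved by every semilinear birational map $\phi$ for which there is a $\Q$-divisor $D'$ with $\vol(D')\le C\vol(D)$ and $H^0(mD)+\phi^*H^0(mD)\subset H^0(mD')$ for all divisible $m$.
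\item Along a very general fiber, a non-zero section of some $mD$ vanishes to order at least $m\eps_1(D)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $i$ and $t$ with $C\,l!\,\eps_{i+1}<t<\eps_i/2$. Both $B_t(D,x)$ and $B_{2t}(D,x)$ have codimension $i$ at $x$. Let $W\ni x$ be a component of the first set of codimension $i$. It is also a component of the second. For every section $s$ of $mD$ we have
\begin{equation}\label{e:diff}
\ord_Ws\ge\ord_xs-mt .
\end{equation}
Indeed, spread $(x,W,s)$ out in a family. As $x$ is very general, the varieties $W$ cover $U$. Differentiation in the parameters \cite[Proposition 2.3]{EKL} gives a section of $mD$ which does not vanish on $W$ and has order at least $\ord_xs-\ord_Ws$ at $x$. This order is at most $mt$, since $W\subset B_t(D,x)$.

A very general point $y\in W$ is very general in $U$, and \eqref{e:diff} gives $B_t(D,y)\subset B_{2t}(D,x)$. Comparing codimensions, we get $B_t(D,y)=W$ near $y$. All very general points are conjugate. So for each of them the set $B_t$ has a single component through the point, and this component does not change when the point moves very generally along it. These components are therefore the fibers of a rational fibration. It is canonical, hence defined over $\kk$. Assertion (2) follows from \eqref{e:diff}, as $t<\eps_1/2$.

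For (1), we have $B_u(D',x)\subset B_u(D,x)$ near $x$ for all $u$, so $\eps_j(D')\ge\eps_j(D)$ for all $j$. By \eqref{e:AI}, $\eps_{i+1}(D')\le C\,l!\,\eps_{i+1}(D)<t$. Hence $B_t(D',x)=W$ near $x$. The same reasoning applies to the graded system $\phi^*H^0(mD)$, which has the same minima as $D$. So our fibration and its pullback by $\phi$ both coincide with the one defined by $D'$.
\end{proof}

\subsection{The square of the generic fiber}

Let $g$ act diagonally on $V\times V$, and let $p_1,p_2$ be the projections. Since $q(V)=0$, every rational divisor class on $V\times V$ has the form $p_1^*D_1+p_2^*D_2$.

\begin{lemma}\label{l:square}
\begin{enumerate}
\item If $D$ is a divisor on $V$ with $\kappa(D)>0$, then $\sum_{i=0}^a(g^i)^*D$ is big for some $a$.
\item Every periodic prime divisor of $V\times V$ is pulled back from a factor.
\item Let $Q\supset\kk$ be a subfield which is algebraically closed in $\kk(V\times V)$, and stable under $g$ and under the exchange of the factors. Then $Q=\kk$ or $Q=\kk(V\times V)$.
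\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be a non-constant quotient of two sections of a multiple of $D$. By primitivity, $\kk(V)$ is algebraic over the field generated by $\kk$ and the $(g^i)^*f$, $i\in\Z$. Finitely many of these functions suffice.

(2) Let $p_1^*D_1+p_2^*D_2$ be the class of a periodic prime divisor dominating both factors. Its slices move, so $\kappa(D_1)>0$. By (1), $V$ has a periodic big class. This contradicts $r\ge1$.

(3) Suppose not. By \S\ref{ss:models}, applied to the main component of $X\times_YX$, there are equivariant morphisms $\mu:U\to V\times V$ and $\psi:U\to B$, with $\mu$ birational and $\kk(B)=Q$. For $H_B$ very ample, write
$$\psi^*H_B=\mu^*(p_1^*D_1+p_2^*D_2)-E$$
with $E$ exceptional, hence periodic. By symmetry, $\psi$ is non-constant on the general slices in both directions. So $\kappa(D_1),\kappa(D_2)>0$.

Let $\gamma$ be a curve in a fiber of $\psi$ through a very general point, and put $\gamma_i=(p_i\mu)_*\gamma$. Then
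$$(g^m)^*D_1\cdot\gamma_1+(g^m)^*D_2\cdot\gamma_2=(g^m)^*E\cdot\gamma$$
is bounded, and both terms on the left are non-negative. Say $\gamma_1\ne0$. By (1), $H_m\cdot\gamma_1$ is bounded, so $F\cdot\gamma_1=0$.

Consider the nef reduction of $F$ \cite{B+}. It is the unique almost holomorphic fibration such that $F$ is numerically trivial on the general fibers and positive on the non-contracted curves through a very general point. It is defined over $\kk$ and preserved by $g$. It contracts $\gamma_1$, and its base is not a point since $F\ne0$. This contradicts primitivity.
\end{proof}

\subsection{Almost invariant polarizations}

Let $\cI$ be the $\Q$-span of the classes of the periodic prime divisors of $V$; then $N\cI=0$. \textbf{For the rest of the section, assume that Theorem \ref{t:prim} fails.} If $F\notin\cI$, put $e=0$. Otherwise $r\ge2$, and we put $e=1$. In both cases $e<r$, and a positive multiple of $N^{2r-e}H$ is the class of an integral divisor $P$ with
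\begin{equation}\label{e:P}
P\notin\cI,\qquad g^*P=P+D_0+\dv(h).
\end{equation}
Here $h$ is a rational function and all components of $D_0$ are periodic.

For an integer $M\ge1$ define
$$J=J_M:=c\,M^{e-2r}\sum_{i=0}^{2r}H_{iM}.$$
From now on, implied constants are independent of $M$. Lagrange interpolation of the polynomial $t\mapsto\exp(tMN)H$ at $t=0,\dots,2r$ shows that, for a fixed large integer $c$, the classes $J\pm P$ are ample and $g^*J\lesssim J$. Expanding in powers of $M$ gives $J\lesssim M^eF+H$. Define $\rho=\rho_M>0$ by
$$\rho^d:=\sup\big\{\vol(D):\ D\in\NS(V_{\bar\kk}),\ D\le J+H_j\ \text{for all }j\in\Z\big\}.$$

Call a class $D$ depending on $M$ \emph{bounded} if $D\lesssim J+H_j$, uniformly in $j$ and $M$. Bounded classes have volume $\lesssim\rho^d$, and they are stable under sums and under $g^*$. The class $J$ is bounded. So is any fixed invariant class, such as $K_V$ or the class of a periodic divisor.

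The set defining $\rho$ is convex and Galois stable, and $\vol^{1/d}$ is concave on the big cone. So this set contains an effective $\Q$-divisor $L_0$ defined over $\kk$ with $\vol(L_0)\ge\rho^d/2$. Represent $J$ by an effective $\Q$-divisor and put $L:=L_0+J$. Then
\begin{equation}\label{e:L}
L+uP\ \text{ is bounded and }\ \vol(L+uP)\simeq\rho^d\qquad(|u|\le1).
\end{equation}

\begin{lemma}\label{l:rho}
We have $\rho\to0$ as $M\to\infty$.
\end{lemma}

\begin{proof}
It suffices to bound $\alpha^d$, where $\alpha$ is a nef and big class on a birational model and $\alpha\le J+H_j$ for all $j$. Let $\nu\ge1$ be the numerical dimension of $F$, and put $u_j=H^\nu H_j^{d-\nu}$. For fixed $i$, the classes $j^{-2r}H_{i-j}$ tend to $F/(2r)!$ as $j\to\infty$. Applying $(g^{-j})^*$ to each product, we get
$$u_j\simeq j^{2r\nu},\qquad H_iH^{\nu-1}H_j^{d-\nu}=(1+o(1))u_j,\qquad H^{\nu-1}H_j^{d-\nu+1}=o(u_j).$$
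So, for $j$ large in terms of $M$, we have $\alpha H^{\nu-1}H_j^{d-\nu}\lesssim M^{e-2r}u_j$. The Khovanskii--Teissier inequalities give
$$\alpha^\nu H_j^{d-\nu}\lesssim M^{\nu(e-2r)}u_j .$$
On the other hand $\alpha\lesssim M^eF+H$, whence $\alpha^{d-\nu}H^\nu\lesssim M^{\nu e}$. The reverse Khovanskii--Teissier inequality \cite{LX} reads
$$\alpha^d\,(H^\nu H_j^{d-\nu})\le\binom d\nu(\alpha^{d-\nu}H^\nu)(\alpha^\nu H_j^{d-\nu}).$$
Thus $\rho^d\lesssim M^{2\nu(e-r)}$, and $e<r$.
\end{proof}

Let $E_x$ be the exceptional divisor of the blow-up of $V$ at a very general point $x$.

\begin{lemma}\label{l:width}
If $D$ is a bounded $\Q$-divisor on $V$ and $D-tE_x$ is pseudo-effective, then $t\lesssim\rho$.
\end{lemma}

\begin{proof}
The class $D$ is pseudo-effective. Let $D_1$ be an effective representative of $D+L$. Then $\eps_1(D_1)\ge t$, and both $D_1$ and $D_1+g^*D_1$ have volume $\simeq\rho^d$. By Lemma \ref{l:gap} and primitivity, $\eps_1(D_1)\lesssim\eps_d(D_1)\le\vol(D_1)^{1/d}$.
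\end{proof}

Let $\Pi\to V\times V$ be the $\PP^1$-bundle which compactifies the $\mathbb G_m$-torsor of $p_1^*P-p_2^*P$. Its function field is $\kk(V\times V)(t)$. Let $\cD(L)$ be the sum of the two boundary sections and of $p_1^*L+p_2^*L$, so that
\begin{equation}\label{e:sections}
H^0(m\cD(L))=\bigoplus_{|j|\le m}H^0(mL+jP)\otimes H^0(mL-jP)\,t^j .
\end{equation}

\begin{lemma}\label{l:jets}
For large $M$ we have $\eps_{2d+1}(\cD(L))\gtrsim\rho^{2d/(2d+1)}$.
\end{lemma}

\begin{proof}
Up to a constant factor, $\vol\cD(L)$ is $\int_{-1}^1\vol(L+uP)\vol(L-uP)\,du$. By \eqref{e:L} it is $\simeq\rho^{2d}$. By \eqref{e:AI} it is enough to show that $\eps_1(\cD(L))\lesssim\eps_{2d+1}(\cD(L))$.

The spaces \eqref{e:sections} are preserved by the scalings of $t$ by $\C^*$, and by $(x,y,t)\mapsto(y,x,t^{-1})$. Lift $g$ birationally to $\Pi$ by $g^*t=t\,h(x)/h(y)$. Put $L'=L+g^*L+D_0^{\rm abs}$, where $D_0^{\rm abs}$ is obtained from $D_0$ by taking absolute values of the coefficients. By \eqref{e:P}, $H^0(m\cD(L'))$ contains \eqref{e:sections} and its pullback by $g$. As $L'$ is bounded, $\vol\cD(L')\lesssim\rho^{2d}$.

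If the assertion fails, then for arbitrarily large $M$, Lemma \ref{l:gap} gives a fibration of $\Pi$ preserved by all these maps. Let $Q$ be the function field of its base, and $Q_0=Q\cap\kk(V\times V)$.

Suppose that $Q=Q_0$. The fibers are then unions of fibers of $\Pi\to V\times V$. Consider the section given by Lemma \ref{l:gap}(2). All its coefficients in \eqref{e:sections} vanish to order $\gtrsim m\rho^{2d/(2d+1)}$ at a very general point of $V\times V$. The maximal vanishing order on a tensor product of spaces of sections is the sum of the maximal orders on the factors. It is $\lesssim m\rho$ by Lemma \ref{l:width}. This contradicts Lemma \ref{l:rho} for large $M$.

So $Q\ne Q_0$. As $Q\ne\kk(\Pi)$, Lemma \ref{l:square}(3) gives $Q_0=\kk$. Take $\varphi\in Q\setminus Q_0$. The rational function $u\mapsto\varphi(ut)$ takes values in $Q$ on $\C^*$, so it lies in $Q(u)$. One of its normalized coefficients is an element $ft^a\in Q$, with $a\ne0$ and $0\ne f\in\kk(V\times V)$. The quotient $g^*(ft^a)/(ft^a)$ lies in $Q_0=\kk$. Therefore the divisor $G=\dv(f)+a(p_1^*P-p_2^*P)$ satisfies
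$$g^*G=G+a(p_1^*D_0-p_2^*D_0).$$
The non-periodic part of $G$ is thus invariant, hence zero. Lemma \ref{l:square}(2) now gives $P\in\cI$, against \eqref{e:P}.
\end{proof}

Let $\xi$ be the tautological class on the $2d$-dimensional bundle $\PP(\cO_V\oplus\Omega_V)$ of rank one quotients. It is effective and relatively ample. So $\xi+2\lambda L$ is big for $\lambda>0$.

\begin{lemma}\label{l:cot}
Uniformly in the integer $\lambda\ge1$, we have $\vol(\xi+2\lambda L)\lesssim(\lambda\rho)^d$.
\end{lemma}

\begin{proof}
Let $\theta$ be a nef and big $\Q$-divisor on a birational model $U$ of the bundle, with $\xi+2\lambda L-\theta$ effective. It suffices to bound $\theta^{2d}$. Let $\alpha\le L$ be nef on a model $V'$ of $V$, with $\alpha^d\ge\rho^d/4$. By flattening we may assume that $V'$ is smooth and that there is a flat morphism $f:U\to V'$. Let $v\in(0,1]$ be the degree of $\theta$ on its fibers. The class
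$$\beta:=\frac{f_*(\theta^{d+1})}{(d+1)v}$$
is nef.

Fix an embedding of $\cO_V\oplus\Omega_V$ in a sum of copies of $\cO(aH)$. Pulling back by $g^j$ embeds the same bundle in a sum of copies of $\cO(aH_j)$. Let $\gamma$ be the normalization of a very general member of a covering family of curves on $V'$. On $U\times_{V'}\gamma$, Siu's criterion shows that $\theta$ minus $s$ times a fiber is big, for rational $0\le s<\beta\cdot\gamma$. Hence, for some $m$, the bundle $\Sym^m(\cO\oplus\Omega_V)|_\gamma$ twisted by a line bundle of degree $m(2\lambda L\cdot\gamma-s)$ has a non-zero section. This forces $s\le(2\lambda L+aH_j)\cdot\gamma$. Therefore $\beta\le2\lambda L+aH_j$ for all $j$.

So the pushforward of $\alpha+\beta/\lambda$ to $V$ is bounded, and $(\alpha+\beta/\lambda)^d\lesssim\rho^d$. In particular $\beta\alpha^{d-1}\lesssim\lambda\alpha^d$. The sequence $w_i=\theta^{d+i}(f^*\alpha)^{d-i}$ is log-concave, with $w_0=v\alpha^d$ and $w_1=(d+1)v\,\beta\alpha^{d-1}$. Thus $\theta^{2d}=w_d\le w_0(w_1/w_0)^d\lesssim(\lambda\rho)^d$.
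\end{proof}

\subsection{Reduction modulo $p$: proof of Theorem \ref{t:prim}}

Put $\eta=1/(2\,(2d)!)$. By Lemma \ref{l:jets} there are integers $\lambda\simeq\rho^{-2d/(2d+1)}$ with $\eps_{2d+1}(\lambda\cD(L))>2d+1$. By Lemma \ref{l:rho}, $\lambda\rho\to0$. We fix $M$ so large that the following hold, for very general $x,y\in V$.
\begin{itemize}
\item[(i)] For some $m$ with $mL$ integral, $m\lambda\cD(L)$ generates $m(2d+1)$-jets at $(y,x,1)$.
\item[(ii)] $4^d\vol(\xi+2\lambda L)<\eta$.
\item[(iii)] On the blow-up at $x$ there is a covering family of curves $\gamma$ with
$$\big(\lambda(L+J)+\tfrac12K_V\big)\cdot\gamma<\eta\,E_x\cdot\gamma .$$
\end{itemize}
Here (ii) comes from Lemma \ref{l:cot}. Condition (iii) comes from Lemma \ref{l:width} applied to $L+J+K_V/(2\lambda)$.

By the orthogonality estimate \cite[Theorem 4.1]{BDPP}, $\xi+2\lambda L$ has an ample Fujita approximation $\theta$ on a smooth model with $(\xi+2\lambda L)\theta^{2d-1}\le2\theta^{2d}$. Choose a very ample multiple $a\theta$, and a flag of smooth complete intersections of members of $|a\theta|$ ending with a curve.

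Spread all these data out over a finitely generated ring, and reduce to $\overline{\mathbb F}_p$ for arbitrarily large primes $p$. We keep the same notation. The map $g$ plays no further role. Put
$$m'=m\lceil p/m\rceil,\qquad\cL=m'\lambda L,$$
so that $m'\ge p$ and $m'/p\to1$. Let $R_x$ be the quotient of $\cO_{V,x}$ by the $p$-th powers of the elements of its maximal ideal. It has dimension $p^d$. Since $x$ and $y$ lie outside the supports of $L$ and $P$, sections can be evaluated there. Consider the space
$$S:=\bigoplus_{|i|\le m'\lambda/p}H^0(\cL+piP)\otimes H^0(\cL-piP).$$

\smallskip\noindent\emph{Step 1. The map $S\to R_y\otimes R_x$ is surjective.}
Products of $m'/m$ of the sections in (i) generate $m'(2d+1)$-jets. So they span $R_y\otimes R_x\otimes\overline{\mathbb F}_p[t]/(t^p-1)$. Now take the coefficient of $t^0$.

\smallskip\noindent\emph{Step 2. For large $p$, the cokernel of $S\to R_x\otimes R_x$ has dimension at least $\eta p^{2d}$.}
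Let $\mathfrak m$ be the maximal ideal of $(x,x)$. The ring $\cO_{V\times V}/\mathfrak m^p$ is a quotient of $R_x\otimes R_x$, of dimension $\binom{p-1+2d}{2d}\ge2\eta p^{2d}$.

Let $\Delta_p$ be the subscheme defined by the $p$-th power of the ideal of the diagonal. For a local unit $u$ on $V$, we have $(p_1^*u/p_2^*u)^p=1$ on $\Delta_p$. So $p(p_1^*P-p_2^*P)$ is canonically trivial on $\Delta_p$. Hence the map $S\to\cO_{V\times V}/\mathfrak m^p$ factors through $H^0(\Delta_p,p_1^*\cL+p_2^*\cL)$. The dimension of this space is at most
$$\sum_{j<p}h^0\big(\Sym^j\Omega_V\otimes\cO(2\cL)\big)\le h^0\big(m'(\xi+2\lambda L)\big).$$

Put $b=2m'/a$. For $j>b$, the divisor $m'(\xi+2\lambda L)-ja\theta$ has negative degree on each member of the flag. Restricting successively to these members gives
$$h^0\big(m'(\xi+2\lambda L)\big)\le(b+1)^{2d-1}\big(b\,(a\theta)^{2d}+1\big)=(4^d\theta^{2d}+o(1))\,p^{2d}.$$
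By (ii) this is less than $\eta p^{2d}$ for large $p$.

\smallskip\noindent\emph{Step 3. The determinant.}
Let $\Phi$ be the absolute Frobenius of $V$. The vector bundle
$$\cE=\Phi_*(\cO(\cL)\otimes R_x)\cong(\Phi_*\cO(\cL))^{\oplus p^d}$$
has rank $p^{2d}$. Its fibers at $y$ and $x$ are $R_y\otimes R_x$ and $R_x\otimes R_x$, up to a Frobenius twist of the scalars. By the projection formula, an element of the $i$-th summand of $S$ gives a map $\cO(-iP)\to\cE$.

By Step 1, we can choose $p^{2d}$ such maps whose sum is an isomorphism at $y$. By Step 2, its determinant vanishes at $x$ to order at least $\eta p^{2d}$. Grothendieck--Riemann--Roch gives $c_1(\Phi_*\cO(\cL))=p^{d-1}(\cL+\frac{p-1}2K_V)$ numerically. So the divisor of the determinant has class
$$p^{2d}\Big(\frac{m'\lambda}p\,(L+uP)+\frac{p-1}{2p}K_V\Big)\qquad\text{for some }|u|\le1 .$$
Subtract $\eta p^{2d}E_x$ and intersect with $\gamma$. Since $|P\cdot\gamma|\le J\cdot\gamma$, we obtain
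$$\Big(\frac{m'\lambda}p(L+J)+\frac{p-1}{2p}K_V\Big)\cdot\gamma\ge\eta\,E_x\cdot\gamma .$$
Letting $p\to\infty$ contradicts (iii). Theorem \ref{t:prim} is proved. \qed

\section{Abelian quotients and consequences}

\subsection{Where the growth is created}

\begin{lemma}\label{l:min}
Let $X\to Y$ be a fibration of projective systems whose generic fiber $W$ has no non-empty proper periodic subvariety. Suppose that $(g^*-1)^3H=0$ in $\Pic(W)_\Q$ for some ample $H$. Then $r(X)\le\max\{2,r(Y)\}$.
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to a torsor under an abelian variety.}
Sets of critical values are invariant. So equivariant covers of $W$ are finite \'etale, and equivariant fibrations of $W$ are smooth. These covers and quotients again have no proper periodic subvariety. We may therefore replace $X$ by a cover, and $Y$ by the Stein factorization.

Periodic rational functions on $W$ are constant, since their zero sets are periodic. By Lemma \ref{l:ros}, applied to a pluricanonical bundle, no step in an equivariant factorization of $X\to Y$ has positive-dimensional fibers of general type. A subvariety of an abelian variety is of general type modulo its stabilizer \cite[Theorem 10.9]{Ue}. It follows that the Albanese map $W\to W_0$ is surjective. Its Stein factorization is \'etale over $W_0$, so it is a fibration. In particular $q(W)\le\dim W$, and we may assume that $q(W)$ is maximal among all covers.

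Factor $W\to W_0$ into primitive steps. Suppose that one of them has positive irregularity. Lemma \ref{l:alb} gives a $g$-abelian variety $A$ and a point $s$ of $A$ which is non-constant along the fibers of this step. On the level cover $W'$ of $W$, the classifying map of $A$ is invariant, hence constant. So $s$ is a morphism from $W'$ to an abelian variety, and it does not contract the components of the fibers of $W'\to W_0$. This contradicts $q(W')=q(W)$.

Thus all steps have irregularity zero. By Theorem \ref{t:prim} their generic fibers have $r=0$, and by Lemma \ref{l:basic}(3) they do not change $r(X)$. Moreover the hypothesis on $H$ descends along such a step $f$, of relative dimension $a$. Indeed, $f$ is smooth, so $(g^*-1)H=f^*R$ for some $R$, and $H'=f_*(H^{a+1})$ is ample. Formula \eqref{e:push} holds in $\Pic_\Q$ and shows that $(g^*-1)H'$ is a multiple of $R$. Hence $(g^*-1)^3H'=0$. So we may assume that $W$ is a torsor under an abelian variety $A$ over $\kk$.

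\smallskip\noindent\emph{Step 2. The abelian case.}
Choose a finite \'etale morphism $s:W\to A$ whose linear part is multiplication by an integer. After replacing $s$ by a translate of a multiple, we have $H=s^*\Theta$ with $\Theta\in\Pic(A)_\Q$ symmetric and ample.

There are finitely many polarizations of a given degree on $A$ up to automorphisms \cite[Theorem 18.1]{Mi}. So, after iteration, the semilinear automorphism of $A$ induced by $g$ is $g_0u$, where $u\in\Aut(A)$ and $g_0$ preserves $\Theta$. We make $A$ a $g$-abelian variety by means of $g_0$. After a further iteration $g_0$ commutes with $u$. Since $(u^m)^*\Theta$ grows at most quadratically, we may also assume that $u=1+v$ with $v^2=0$. Then
\begin{equation}\label{e:rec}
(g^m)^*s=u^ms+b_m,\qquad b_m\in A(\kk),\qquad b_{m+1}=ub_m+(g^m)^*b_1 .
\end{equation}

Let $\dagger$ be the Rosati involution of $\Theta$. The class $(g^m)^*H=(u^ms+b_m)^*\Theta$ is a polynomial of degree at most $2$ in $m$. Its antisymmetric part corresponds, through the polarization, to $a_m=(u^\dagger)^mb_m$. So $a_m$ has degree at most $2$. Hence $b_m=(1-mv^\dagger)a_m$ has degree at most $3$, and its cubic coefficient $w\in\Lambda_\R$ lies in the image of $v^\dagger$.

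By Lemma \ref{l:height}, $r(X)\le\max\{r(Y),1,\deg b_m\}$, where the degree is taken in $\Lambda_\R$. This finishes the proof if $r(Y)\ge3$. Otherwise $\delta(b_1)\le2$, and the cubic terms in \eqref{e:rec} give $vw=0$. Since $v^\dagger$ is the adjoint of $v$ for the N\'eron--Tate pairing, we get $w=0$.
\end{proof}

\begin{proposition}\label{p:nogain}
Let $\pi:X\to Y$ be a primitive fibration of projective systems with $q(V)=0$. If $r(X)>\max\{1,r(Y)\}$, then $r(X)=2$ and $\dim X\ge4$.
\end{proposition}

\begin{proof}
Let $H$ be ample on $X$. By Lemma \ref{l:basic}(3) we have $r(V)\ge1$. By Theorem \ref{t:prim}, $V$ contains a periodic divisor and $(g^*-1)^3H=0$ in $\Pic(V)_\Q$. As $2r(X)\ge4$, the sequence \eqref{e:exact} shows that $N^{2r(X)}H$ is the pullback of a non-zero class on $Y$.

Let $W\subsetneq V$ be a periodic subvariety of minimal dimension. It is smooth. Let $X_1$ be a functorial resolution of its closure in $X$. Since $X_1$ dominates $Y$, the class $N^{2r(X)}H$ stays non-zero on $X_1$. So $r(X_1)=r(X)$. Lemma \ref{l:min}, applied to the Stein factorization of $X_1\to Y$, gives $r(X)=2$. Finally $\dim X_1\ge3$ by \eqref{e:DLOZ}.
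\end{proof}

\begin{proposition}\label{p:point}
Let $X$ be a projective system with $r(X)\ge3$, or with $r(X)=2$ and $\dim X=3$. Then there are a simple $g$-abelian variety $A$ over $\C(X)$ and a point $s\in A(\C(X))$ with $\delta(s)=r(X)$.
\end{proposition}

\begin{proof}
Factor the map from $X$ to a point into primitive steps. Take the step $X_i\to X_{i-1}$ with $r(X_{i-1})<r(X_i)=r(X)$. Its generic fiber has positive irregularity by Proposition \ref{p:nogain}, and it is not of general type by Lemma \ref{l:basic}(1). Lemmas \ref{l:alb} and \ref{l:height} give $A$ and $s$ with $\delta(s)=r(X)$. Extend the scalars to $\C(X)$. After iteration, $g$ commutes with $\End(A)$, so it preserves all abelian subvarieties. A multiple of $s$ is a sum of points of simple subvarieties, and one of these points has $\delta=r(X)$.
\end{proof}

\subsection{Automorphisms of fast growth: proofs of Theorems \ref{t:str} and \ref{t:rigid}}\label{ss:str}

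\begin{proof}[Proof of Theorem \ref{t:str}]
The argument covers both cases of Proposition \ref{p:point}. Take $A$ and $s$ as there. Let $X'\to X$ be the level cover and $\Gamma$ its Galois group. The group $\Gamma$ acts on $\cU\to\cM$ by changing the basis of the $3$-torsion. So the stabilizer of a point of $\cM$ acts faithfully on the fiber. Points of $A(\C(X))$ give $\Gamma$-equivariant maps $X'\dto\cU$.

Put $s_j=(g^*-1)^{r-j}s$ for $0\le j\le r$, and $c=(g^*-1)s_0$. Then
$$g^*s_j=s_j+s_{j-1}\quad(j\ge1),\qquad\hat h(s_0)>0,\qquad\hat h(c)=0.$$
After multiplying $s$ by an integer, either $c=0$ or $c$ is a non-torsion point of the trace.

We will use the following case of \cite[Theorem 7.2]{RRZ}. If the multiples of a point $a$ are Zariski dense in an abelian variety, then the map
$$(x_1,\dots,x_l)\mapsto(x_1+a,\,x_2+x_1,\dots,x_l+x_{l-1})$$
preserves no non-empty proper closed subset.

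If $c\ne0$, then $A$ is constant because it is simple, and $\Gamma$ is trivial. By the fact just recalled, $(s_0,\dots,s_r):X\to A^{r+1}$ is dominant. This is case (b).

Suppose that $c=0$. Let $B_0\subset\cU$ be the closure of the image of the $g$-invariant map $s_0$. Let $\cA\to B_0$ be the pullback of $\cU\to\cM$, and $\sigma$ its tautological section. We have $\dim B_0\ge1$ since $\hat h(s_0)>0$. As $A$ is simple, the multiples of $\sigma$ are Zariski dense. Applying the same fact to the generic fiber, we see that $(s_1,\dots,s_r):X'\dto\cA^r$ is dominant.

We claim that $B_0$ is complete. If not, there is a smooth curve $C$, a point $0\in C$, and a map $C\setminus\{0\}\to B_0$ through a general point, such that the induced map to $\cM$ does not extend to $0$. The local monodromy on $H^1(\cA_t,\Q)$ is then non-trivial, and it is unipotent because of the level structure. So the weight zero part $W_0$ of the limit mixed Hodge structure is non-zero and fixed by the monodromy.

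Pull $X'$ back to $C$, take a component dominating $\cA^r\times_{B_0}C$, and resolve equivariantly. We obtain a projective family $\mathcal X\to C$ with smooth total space, whose fiber $\mathcal X_0$ has simple normal crossings support. An iterate of $g$ acts on it \emph{holomorphically} over $C$. The surjections $\mathcal X_t\to\cA_t^r$ embed $W_0^{\oplus r}$ in the monodromy invariants of $H^1(\mathcal X_t,\Q)$. By the local invariant cycle theorem \cite{Cl,St}, $H^1(\mathcal X_0,\Q)$ surjects onto these invariants as a mixed Hodge structure. Its weight zero part is the first cohomology of the dual complex, on which $g$ has finite order. But $g$ has infinite order on $W_0^{\oplus r}$, since $r\ge2$. This proves the claim.

Let $B\to B_0$ be a $\Gamma$-equivariant resolution, and $T=\cA^r\times_{B_0}B$. An element of $\Gamma$ acting trivially on $B$ fixes all multiples of $\sigma$, so it is trivial. The space $\cM$ is uniformized by a bounded domain, so the fiber powers of $\cU$ contain no complete rational curve. Hence $T$ is not uniruled. This is case (a).

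In both cases $r(T)\le r(X')=r$. The last coordinate on $T$ is a point with $\delta=r$, since it pulls back to $s$. So $r(T)=r$ by Lemma \ref{l:height}.
\end{proof}

\begin{lemma}\label{l:RT}
In Theorem \ref{t:str}, assume that $r\ge5$. Then $T\to T/\Gamma$ is \'etale in codimension one, and $T/\Gamma$ has canonical singularities and is not uniruled.
\end{lemma}

\begin{proof}
We may assume that we are in case (a). The \emph{age} of a linear map of finite order with eigenvalues $\exp(2\pi\sqrt{-1}\,a_j)$, $0\le a_j<1$, is $\sum a_j$. By the Reid--Tai criterion \cite{Re}, the first two assertions hold if every $\gamma\ne1$ has age at least $1$ at each of its fixed points.

Take a fixed point over $b\in B$. The eigenvalues there are those on $T_bB$, together with $r$ copies of those on ${\rm Lie}\,\cA_b$. Let $\zeta_j=\exp(2\pi\sqrt{-1}\,a_j)$, $1\le j\le l$, be the eigenvalues different from $1$ on ${\rm Lie}\,\cA_b$. We have $l\ge1$. As $\gamma$ preserves a lattice, $\prod|1-\zeta_j|^2$ is a positive integer. Since $|1-\zeta_j|\le2\pi a_j$, the inequality of arithmetic and geometric means gives $\sum a_j\ge l/(2\pi)$. If $l\ge2$, the age is therefore at least $r/\pi>1$.

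If $l=1$, then $\zeta_1$ has degree at most $2$ over $\Q$, so $\gamma$ has order at most $6$. It acts non-trivially on $T_bB$. So it has at least $r+1\ge6$ eigenvalues different from $1$, and each contributes at least $1/6$ to the age.

Finally $K_T$ is pseudo-effective, because $T$ is not uniruled \cite{BDPP}. By the first two assertions, so is the canonical class of a resolution of $T/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
The displayed automorphism of $E^n$ has $r=n-1$ by \cite[\S4.1]{DLOZ}, so the condition is sufficient. Conversely, let $r=n-1$. The proof of Theorem \ref{t:str} applies, and $\dim T\le r+1$. In case (b), $A$ is then an elliptic curve.

In case (a), both $B_0$ and the fibers of $\cA$ have dimension one. The modular curve $\cM$ is affine and $B_0$ is complete. So $B_0$ is a fiber $E$ of $\cU\to\cM$, and $\sigma$ is the identity map of $E$. Thus $T=E^n$, and $\Gamma\subset\Aut(E,0)$ acts diagonally.

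For $n\ge6$, Lemma \ref{l:RT} shows that $E^n/\Gamma$ has Kodaira dimension zero. Hence $\kappa(X)\ge0$.
\end{proof}

\subsection{Rationally connected fibrations: proofs of Theorems \ref{t:main} and \ref{t:rel}}

\begin{proof}[Proof of Theorem \ref{t:rel} for projective $X$]
The generic fiber $V$ over $\kk=\C(Z)$ has $q(V)=0$. For $d\le2$ the result follows from Lemma \ref{l:basic}(2) and (3). So let $d\ge3$. We may assume that $r=r(X)\ge3$ and $r>r(Z)$. We use the notation of \S\ref{ss:str}.

Suppose that $r\ge5$. By Lemma \ref{l:RT}, the map $X\dto T/\Gamma$ contracts the general fibers of $X\to Z$. So $r(Z)\ge r(T)=r$, a contradiction. Hence $r\le4$.

It remains to prove that $r\le d-1$. Let $\hat h_V$ be the N\'eron--Tate height on $A$ for the function field $\kk(V)/\kk$. Suppose that $\hat h_V(s_0)=0$. Then the $\kk(V)/\kk$-trace of $A$ is non-zero. Since $A$ is simple, it is defined over $\kk$, together with its polarization and the action of $g$. As $q(V)=0$, the point $s$ is defined over $\kk$ too. Lemma \ref{l:height} gives $r\le r(Z)$, again a contradiction.

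So $\hat h_V(s_0)>0$, and $\hat h_V((g^m)^*s)\simeq m^{2r}$. The estimate \eqref{e:height} holds on $V$ with the same proof, and bounds this quantity by a multiple of $m^{2r(V)}$. By Lemma \ref{l:basic}(2), $r\le r(V)\le d-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rel} in general]
Let $X\to X_a$ and $Z\to Z_a$ be the algebraic reductions. Let $X\to Y$ be the Stein factorization of $X\to Z\times X_a$. By \S\ref{ss:models} we may assume that all these spaces are systems and all the maps are holomorphic. Then $X_a$ and $Z_a$ are projective, and $r(Y)=\max\{r(Z),r(X_a)\}$.

The images in $X_a$ of the fibers of $\pi:X\to Z$ define a meromorphic map $Z\dto{\rm Chow}(X_a)$, which factors through $Z_a$. So these images are the general fibers of $X_a\to Z_a$. They are rationally connected of dimension at most $d$. The projective case gives
$$r(X_a)\le\max\{r(Z),\min\{d,5\}-1\}.$$
It is now enough to show that $r(X)=r(Y)$.

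Since the fibers of $\pi$ are rationally connected, all holomorphic $2$-forms on $X$ come from $Z$. A rational class close to a K\"ahler class is therefore of the form $\alpha=\omega+\pi^*(\varphi+\bar\varphi)$, with $\omega$ K\"ahler and $\varphi\in H^{2,0}(Z)$. Let $v$ be its degree on the fibers. By \eqref{e:push}, the rational class
$$\alpha-\frac{\pi^*\pi_*(\alpha^{d+1})}{(d+1)v}$$
has type $(1,1)$. So $X$ carries a line bundle which is very ample on the general fibers of $\pi$, hence on those of $X\to Y$.

All meromorphic functions on $X$ are constant on the latter fibers. By Lemma \ref{l:ros} for the identity automorphism, these fibers are almost homogeneous under linear algebraic groups. Such manifolds have big anticanonical divisor, by Fu and Zhang \cite[Theorem 1.2]{FZ}. We conclude by Lemma \ref{l:basic}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (see \S\ref{ss:opt} for the examples)]
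If $z=n$, the bound is \eqref{e:DLOZ}. Otherwise apply Theorem \ref{t:rel} to a model of the maximal rationally connected fibration, and \eqref{e:DLOZ} to its base. This gives $r(X)\le n^\flat-1$.

The passage to $H^{p,q}$ is as in \cite[\S3.3]{DLOZ}. The norm of $(g^m)^*$ on $H^{p,p}$ is comparable to $\|(g^m)^*\omega^p\|\lesssim m^{2p\,r(X)}$. By duality, $p$ can be replaced by $p'$. Finally, the square of the norm on $H^{p,q}$ is at most a constant times the product of the norms on $H^{p,p}$ and $H^{q,q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nil}]
We may assume that $G$ acts unipotently on $H^{1,1}(X,\R)$. Put $a=2\max\{z,5\}-1$. By Theorem \ref{t:main}, the identity $(h-1)^a=0$ holds on the image of $G$, hence on its Zariski closure. Every element $x$ of the Lie algebra of this closure thus satisfies $x^a=0$, and so $({\rm ad}\,x)^{2a-1}=0$. By Zelmanov's theorem \cite{Ze}, a Lie algebra in characteristic zero with this Engel identity is nilpotent, of class bounded in terms of $a$.
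\end{proof}

\section{Explicit examples}

\subsection{Optimality in Theorem \ref{t:main}}\label{ss:opt}

Let $E$ be the elliptic curve with an automorphism group $\mu_6$ of order $6$. The map
$$\tau_j(x_1,\dots,x_j)=(x_1,\,x_2+x_1,\dots,x_j+x_{j-1})$$
of $E^j$ has $r=j-1$ and commutes with the diagonal action of $\mu_6$. It induces an automorphism with $r=j-1$ of a functorial resolution $R_j$ of $E^j/\mu_6$. We have $R_1=\PP^1$, and $R_j$ is rationally connected for $2\le j\le5$; see \cite[\S4.2.3]{DLOZ}.

Given $0\le z\le n$, put $j=\min\{n-z,5\}$ and
$$X=E^z\times R_j\times\PP^{n-z-j},\qquad g=\tau_z\times\tau_j\times{\rm id},$$
omitting factors of dimension zero. The maximal rationally connected quotient of $X$ is $E^z$, and $r(X)=\max\{z,j\}-1=n^\flat-1$.

\subsection{Examples related to Theorem \ref{t:rigid}}

Let $f:C\to E$ be a ramified cover of curves. The automorphism
$$(w,x_2,\dots,x_n)\mapsto(w,\,x_2+f(w),\,x_3+x_2,\dots,x_n+x_{n-1})$$
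of $C\times E^{n-1}$ has $r=n-1$, and this manifold has Kodaira dimension one. So the map in Theorem \ref{t:rigid} cannot always be chosen birational. The hypothesis $n\ge3$ is also needed: consider the translation by a section of infinite order on a non-isotrivial elliptic surface.

The unitriangular groups acting on $E^z$ and $R_j$ give zero entropy subgroups with $c_{\rm ess}=n^\flat-1$ on the manifolds of \S\ref{ss:opt}. Our proof of Corollary \ref{c:nil} does not reach this value.

\begin{question}
Does every zero entropy subgroup $G\subset\Aut(X)$ satisfy $c_{\rm ess}(G,X)\le n^\flat-1$?
\end{question}

\end{document}
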